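\documentclass[10pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{remark}[lem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\SW}{SW}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\CP{\mathbb{CP}}
\def\bT{\mathbf{T}}
\def\cT{\mathcal{T}}
\def\eps{\epsilon}
\def\w{\omega}
\def\tX{\widetilde{X}}

\begin{document}

\title{Bounded Gromov width in general type\\ via symplectic sums and wall crossing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper we construct closed integral symplectic $4$-manifolds of general type, with
$b_2^+>1$, whose Gromov widths stay bounded while their volumes tend to infinity.
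Non-squeezing is thus possible without a ruling, and although all Gromov invariants with a
point constraint vanish. The examples are blow-ups of symplectically aspherical manifolds
with unbounded packing numbers. The obstruction comes from a new existence theorem for
holomorphic curves when $b_2^+$ is large. We sum a manifold to itself along tori, twist the
necks to get a family with a wall crossing, and compare the genus of the resulting curves
with the Gromov norm of their class.
\end{abstract}

\section{Introduction}

In \cite{BLW14} Borman, Li and Wu combined symplectic cutting with inflation to show that,
in a rational or ruled manifold, the ball packings of the complement of a Lagrangian $S^2$
or $\mathbb{RP}^2$ form a connected space. Like the theory of ball packings on which it is
built \cite{MP94, Bi97, Mc98, LL01a}, their argument needs $b_2^+=1$, where Seiberg--Witten
wall crossing supplies an abundance of holomorphic curves. When $b_2^+>1$ no Gromov
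invariant counts curves through a generic point \cite{Ta00}, and it has been unclear how much
rigidity is left. In this paper we find a substitute for the missing curves on a class of
manifolds with arbitrarily large $b_2^+$, and we show that the rigidity can be as strong as
in a ruled surface.

Let $B(c)=\{z\in\C^2:\pi|z|^2\le c\}$ be the closed ball of capacity $c$ and volume $c^2/2$.
The \emph{Gromov width} $c_G(X,\w)$ is the supremum of the $c$ for which $B(c)$ embeds
symplectically in $(X,\w)$. Our main result is the following.

\begin{thm}\label{t:width}
There are a constant $C$ and closed connected symplectic $4$-manifolds $(Z_n,\w_n)$, with
integral symplectic class, $b_2^+>1$ and symplectic Kodaira dimension $2$, such that
$$
c_G(Z_n,\w_n)\le C \quad\mbox{for all $n$}\qquad\mbox{and}\qquad \vol(Z_n,\w_n)\to\infty .
$$
\end{thm}

\noindent
The familiar closed manifolds with bounded width and unbounded volume are the ruled ones,
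where the bound is Gromov's non-squeezing theorem \cite{Gr85} and comes from a holomorphic
sphere through the center of the ball. In $Z_n$ the only holomorphic spheres, for a generic
almost complex structure, are finitely many exceptional ones.

Earlier results pointed in the opposite direction. If $b_2^+=1$ and the manifold is neither
rational nor ruled, then volume is the only obstruction to a ball packing
\cite{Bi97, Mc98, LL01a}, so that $c_G=\sqrt{2\vol}$. For $b_2^+>1$, Latschev, McDuff and
Schlenk \cite{LMS13} filled every linear $4$-torus by one ball, and Entov and Verbitsky
\cite{EV16} showed that packings of K\"ahler tori and K3 surfaces are unobstructed.
Every closed symplectic $4$-manifold is filled by $k$ equal balls for all sufficiently large
$k$, by Biran \cite{Bi99} and Buse--Hind--Opshtein \cite{BHO16}. ECH capacities give no
upper bound, since they are infinite on closed manifolds \cite{Be26}. Biran \cite{Bi01} has
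conjectured that $c_G\ge1$ whenever the class is integral. Theorem~\ref{t:width} shows that,
even in general type, there is no such lower bound tending to infinity with the volume.

The manifolds $Z_n$ are blow-ups of the minimal manifolds in the next theorem. By an
\emph{iterated blow-up with weights $c_1,\dots,c_k$} we mean the result of $k$ successive
symplectic blow-ups, the $i$-th along an embedded copy of $B(c_i)$ in the preceding manifold.
Every packing by $k$ disjoint balls gives one.

\begin{thm}\label{t:packing}
There are closed connected symplectic $4$-manifolds $(X_n,\w_n)$, $n\ge1$, with $b_2^+>1$,
Kodaira dimension $2$ and no nonzero spherical class in $H_2$, that have the following
properties.
\begin{enumerate}[(1)]
\item We have $99n<[\w_n]^2<101n$, and there is a positive integer $N$ such that $N[\w_n]$
is integral for all $n$.
\item If $k\le n$ and $(X_n,\w_n)$ has an iterated blow-up with weights $c_1,\dots,c_k$, then
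$$
c_1^2+\dots+c_k^2<(1-10^{-4})\,[\w_n]^2 .
$$
\end{enumerate}
\end{thm}

\noindent
The constants are not optimized. What matters is that the uncovered fraction of the volume
stays fixed while the number of balls grows linearly with the volume.

Recall that the \emph{packing number} is the least $P$ such that, for every $k\ge P$,
packings by $k$ equal balls fill arbitrarily nearly all of the volume. It equals $1$ for
manifolds with $b_2^+=1$ that are not rational or ruled. The two theorems have the following
immediate consequences.

\begin{cor}\label{c:numbers}
\begin{enumerate}[(1)]
\item (Packing numbers) The symplectically aspherical manifold $X_n$ has packing number
greater than $n$.
\item (Covering numbers) The number of symplectic balls needed to cover $Z_n$ tends to
infinity with $n$.
\end{enumerate}
\end{cor}

The obstruction is not a curve of small area that exists for every almost complex structure.
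Instead, a packing that is too large would produce a deformation of symplectic forms along
which a holomorphic curve must appear at some moment, and the genus of this curve would be too
small for its degree over a hyperbolic surface.

The existence of the curve is Theorem~\ref{t:curves}. It applies to any manifold with
$b_2^+-1$ disjoint, homologically independent symplectic tori of square zero whose areas are
in fixed integer ratios. Where \cite{BLW14} cuts a manifold open in order to find curves, we
sum it to itself. Translations in the necks of the sum then provide the parameters needed for
a family wall crossing, much as the twistor sphere does for a K3 surface \cite{BL00, LL01b}.
The use of Taubes' equations over families of symplectic forms goes back to Kronheimer
\cite{Kr97}. The tori have to avoid a packing about which we know nothing, and we arrange
this by the knot surgery of Fintushel and Stern \cite{FS98}, which gives their classes nonzero
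Gromov invariants (compare \cite{IP99}).

Here is a plan of the paper. In Section~\ref{s:sums} we state Theorem~\ref{t:curves} and
build the family of symplectic sums. In Section~\ref{s:curves} we find holomorphic curves in
this family and prove Theorem~\ref{t:curves}. In Section~\ref{s:examples} we construct the
manifolds $X_n$. In Section~\ref{s:packings} we prove Theorems~\ref{t:packing}
and~\ref{t:width} and say what remains open. The numerical constants are checked in the
appendix.

\section{Symplectic sums along tori}\label{s:sums}

We identify $H^2$ with $H_2$ by Poincar\'e duality, and coefficients are real unless stated
otherwise. The \emph{Gromov norm} $\|\cdot\|$ is the $\ell^1$-seminorm on $H_2$ \cite{Gr82}.
It does not increase under continuous maps, it vanishes on the sphere, and the fundamental
class of a surface of genus $g\ge1$ has norm $4g-4$. A \emph{$J$-holomorphic cycle} is a
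finite sum, with positive integer coefficients, of closed irreducible $J$-holomorphic curves.

\begin{defn}\label{d:tori}
Let $X$ be a closed connected oriented $4$-manifold with $b_2^+(X)=p+2$, where $p\ge1$.
A \emph{deformation with tori} on $X$ is a smooth path $\w_t$, $t\in[0,1]$, of symplectic
forms inducing the orientation, together with smooth families $T_0^t,\dots,T_p^t$ of embedded
$\w_t$-symplectic tori, such that:
\begin{enumerate}[(1)]
\item for each $t$ the tori are pairwise disjoint and have self-intersection zero, and their
classes $T_0,\dots,T_p$ are linearly independent;
\item there are positive integers $\mu_j$ with $[\w_t]\cdot T_j=\mu_j\,[\w_t]\cdot T_0$ for
all $t$ and $j$.
\end{enumerate}
\end{defn}

\noindent
We write $K$ for the canonical class and $I\subset H_2(X)$ for the span of the $T_j$.
An \emph{exceptional class} is the class of an embedded $(-1)$-sphere that is symplectic for
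some $\w_t$.

\begin{thm}\label{t:curves}
For every deformation with tori there is a constant $C_0$ with the following property.
Suppose that $A\in H^2(X;\Z)$ has $A^2>C_0$ and satisfies:
\begin{enumerate}[(a)]
\item $A\cdot T_j=\mu_j\,A\cdot T_0>0$ for all $j$;
\item $A\cdot E>0$ and $T_j\cdot E=0$ for all $j$ and all exceptional classes $E$;
\item $A^2-K\cdot A-2\sum_{j=1}^p A\cdot T_j\ge b_1(X)$;
\item there are $t_0<t_1$ such that $[\w_t]\cdot A\ge-1$ on $[t_0,t_1]$, with equality at
both ends, and $[\w_{t_0}]\cdot[\w_{t_1}]\le0$.
\end{enumerate}
Then for some $t$ and some $\w_t$-compatible $J$ there is a $J$-holomorphic cycle whose class
lies in $A+I$, and
\begin{equation}\label{e:norm}
\|A\|\le 2\,(A^2+K\cdot A).
\end{equation}
\end{thm}

\noindent
We fix a deformation with tori until the end of Section~\ref{s:curves}.

\subsection{The sum construction}

By isotopy extension and the symplectic neighborhood theorem with parameters, we may pull
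back $\w_t$ by an isotopy and assume the following. The tori do not depend on $t$, and they
have disjoint neighborhoods $T^2\times D$ on which $\w_t$ is a multiple of $dx\wedge dy$,
depending only on $t$, plus the standard area form of the disk $D\subset\C$. For $1\le j\le p$
put $T_j^+=T_j$, and let $T_j^-$ be the image of
$$
\R/\mu_j\Z\times\R/\Z\to T_0\times D,\qquad
(x,y)\mapsto\big(x,\,y,\,z_j+\eps e^{2\pi i x/\mu_j}\big),
$$
where the $z_j$ are distinct interior points of $D$ and $\eps$ is small. This is an embedded
symplectic torus in the class $\mu_jT_0$, so it has the same area as $T_j^+$ for all $t$.
The $2p$ tori $T_j^\pm$ are disjoint and their classes span $I$. Let $\bT$ be their union.

Normalizing once more, we give the $T_j^\pm$ disjoint closed neighborhoods
$T^2\times\{\pi|z|^2\le h_0\}$, with union $U$, on which
\begin{equation}\label{e:normal}
\w_t=w_j(t)\,dx\wedge dy+dh\wedge d\varphi .
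\end{equation}
Here $h=\pm\pi|z|^2$ and $\varphi=\pm\frac1{2\pi}\arg z\in\R/\Z$ near $T_j^\pm$.
Gompf's symplectic sum \cite{Go95} of each $T_j^+$ with $T_j^-$ is a closed manifold $Y$
containing $p$ \emph{necks} $T^2\times[-h_0,h_0]\times S^1$, with coordinates
$(x,y,h,\varphi)$, such that
$$
Y\setminus\{h=0\}=X\setminus\bT .
$$
By \eqref{e:normal} the form $\w_t$ extends to a symplectic form $\w_t^\sharp$ on $Y$.
Call a closed $2$-form $\eta$ on $X$ \emph{balanced} if there are constants $q_j$ such that
$\eta=q_j\,dx\wedge dy$ on the neighborhoods of both $T_j^+$ and $T_j^-$. A balanced form
also extends to a closed form $\eta^\sharp$ on $Y$. The integral of a product of two such
extensions over $Y$ is the same as the original integral over $X$.

Fix a smooth function $\zeta:\R\to[0,1]$ that is $0$ on $(-\infty,-\frac12]$ and $1$ on
$[\frac12,\infty)$. For $\tau\in(0,h_0]$ and $s=(s_j^x,s_j^y)_{j=1}^p\in\R^{2p}$ consider the
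closed form
$$
\rho_j(s)=d\zeta(h/\tau)\wedge(s_j^x\,dy-s_j^y\,dx),
$$
supported in the $j$-th neck. The classes of these forms do not depend on $\tau$. They span
the subspace $R\subset H^2(Y)$ generated by the \emph{rim tori}, the products of a circle in
$T^2$ with the $\varphi$-circle. Put $d=\dim R$. Multiplying forms shows that $R$ is
isotropic and is orthogonal to all the classes $[\w_t^\sharp]$ and $[\eta^\sharp]$.

\begin{lem}\label{l:bplus}
We have $b_2^+(Y)=d+2$.
\end{lem}

\begin{proof}
Let $W=X\setminus\bT$ and let $b_2^+(W)$ be the largest dimension of a positive definite
subspace of $H_2(W)$. The subspace $I$ is isotropic and $I^\perp$ is the image of $H_2(W)$,
so $b_2^+(X)=\dim I+b_2^+(W)$. Hence $b_2^+(W)=1$. Let $I'\subset H_2(Y)$ be the image of the
second homology of the necks. It is isotropic and $(I')^\perp$ is again the image of
$H_2(W)$, so $b_2^+(Y)=\dim I'+1$.

Now $I'$ is spanned by $R$ and by the tori $T^2\times\mathrm{pt}$ of the $p$ necks. Thus
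$\dim I'-d$ is the rank of the map $R^\perp\to\R^p$ that evaluates a class on these $p$ tori.
A class in $R^\perp$ restricts to a multiple of $[dx\wedge dy]$ on each neck, so it equals
$[\eta^\sharp]$ for a balanced form $\eta$. Then $q_j=[\eta]\cdot T_j^-=\mu_j[\eta]\cdot T_0$,
and the rank is at most one. The class $[\w_t^\sharp]$ shows that it is exactly one.
\end{proof}

Suppose that $A$ satisfies (a), and put $q_j=A\cdot T_j^+=A\cdot T_j^->0$. Take a Hermitian
line bundle on $X$ with Chern class $A$. We can give it a connection that, on the
neighborhoods of $T_j^+$ and $T_j^-$, is pulled back from one and the same connection of
constant curvature on $T^2$. Bundle and connection then extend from $W$ to $Y$. We denote the
Chern class of the extension by $A^\sharp$. It is represented by $\eta^\sharp$, where $\eta$
is the balanced Chern form, and therefore
\begin{equation}\label{e:sharp}
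(A^\sharp)^2=A^2,\qquad A^\sharp\cdot[\w_t^\sharp]=A\cdot[\w_t],\qquad A^\sharp\in R^\perp .
\end{equation}

\begin{lem}\label{l:index}
If $A$ satisfies (a) and (c), then the Dirac operator of the canonical spin$^c$ structure of
$Y$, twisted by $A^\sharp$, has positive index.
\end{lem}

\begin{proof}
Take a generic section of the canonical bundle of $X$ that equals $(dx+i\,dy)\wedge dz$ on
$U$. Its restriction to $X\setminus U$ extends over each neck with two zeros along tori
$T^2\times\mathrm{pt}$, counted with signs. Hence
$K_Y\cdot A^\sharp=K\cdot A+2\sum_{j=1}^p q_j$. The manifolds $X$ and $Y$ have the same Euler
characteristic and signature, so the complex index is
$$
\tfrac12\Big(A^2-K\cdot A-2\sum_{j=1}^p q_j\Big)+\tfrac12\big(1-b_1(X)+b_2^+(X)\big),
$$
which is positive by (c).
\end{proof}

\subsection{Twisting the necks}\label{s:twist}

Choose a path of $\w_t$-compatible almost complex structures $J_t$ on $X$ that equal the
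standard product complex structure on $U$, and that is generic subject to this condition.
Then every irreducible $J_t$-holomorphic curve $C$ of geometric genus $g$ satisfies
\begin{equation}\label{e:generic}
K\cdot C\le g-1 .
\end{equation}
Indeed, a curve contained in $U$ is a torus $T^2\times\mathrm{pt}$ by the maximum principle.
Any other curve has an injective point outside $U$, so its index $2(g-1-K\cdot C)$ is at least
$-1$, and the index is even.

For $\tau\in(0,h_0]$ put $Y_\tau=Y\setminus\{|h|\le\tau\}$, which is also an open subset of
$X$. Extend $J_t|_{Y_\tau}$ to an $\w_t^\sharp$-compatible structure $J_{t,\tau}$ on $Y$. We
do this so that, on each neck, it is the product of the standard structure on $T^2$ with a
complex structure on the annulus that depends smoothly on $\tau$.

Choose $d$ of the $2p$ coordinate vectors of $\R^{2p}$ whose classes $[\rho_j]$ form a basis
of $R$, and let $\R^d\subset\R^{2p}$ be their span. For $s\in\R^d$ define a diffeomorphism of
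the $j$-th neck by
$$
\Phi_s(x,y,h,\varphi)=\big(x+\zeta(h/\tau)s_j^x,\;y+\zeta(h/\tau)s_j^y,\;h,\;\varphi\big).
$$
It satisfies $\Phi_s^*(dx\wedge dy)=dx\wedge dy+\rho_j(s)$. Where $|h|\ge\tau/2$ it is a
translation, so there it preserves $\w_t^\sharp$ and $J_{t,\tau}$. We therefore get a
compatible pair
$$
(\Omega_{s,t,\tau},\,J_{s,t,\tau})
$$
on $Y$ that equals $\Phi_s^*(\w_t^\sharp,J_{t,\tau})$ on the necks and $(\w_t,J_t)$ on
$Y_\tau$. Its class lies in $[\w_t^\sharp]+R\subset R^\perp$. In particular, its products with
$A^\sharp$ and with the other classes $[\Omega_{s',t',\tau'}]$ can be computed on $X$.

The parameter $s$ runs over a noncompact space, but the family is periodic. For $A$
satisfying (a), put $\rho_A(s)=\sum_j q_j[\rho_j(s)]$. Since all the $q_j$ are nonzero,
$\rho_A:\R^d\to R$ is an isomorphism.

\begin{lem}\label{l:periodic}
For $\gamma\in\Z^d$ the map $\Phi_\gamma$ extends by the identity to a diffeomorphism of $Y$,
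and
$$
\Phi_\gamma^*(\Omega_{s,t,\tau},J_{s,t,\tau})=(\Omega_{s+\gamma,t,\tau},J_{s+\gamma,t,\tau}),
\qquad \Phi_\gamma^*A^\sharp=A^\sharp+\rho_A(\gamma),\qquad \Phi_\gamma^*|_R=\mathrm{id}.
$$
\end{lem}

\begin{proof}
Integer translations of $T^2$ are trivial, and $\Phi_s\circ\Phi_\gamma=\Phi_{s+\gamma}$ on the
necks. The other two formulas already hold for the forms $\eta^\sharp$ and $\rho_j$.
\end{proof}

\section{Holomorphic curves from wall crossing}\label{s:curves}

\subsection{The Seiberg--Witten equations}

Let $(\Omega,J)$ be a compatible pair on a closed connected $4$-manifold $Y$. Its metric
gives a splitting $H^2(Y)=H^+\oplus H^-$ and an $L^2$ norm $|\cdot|$ on cohomology. Twist the
canonical spin$^c$ structure by a Hermitian line bundle with Chern class $B$. For $r\ge1$,
Taubes' equations \cite{Ta96} for a connection $a$ on this bundle and a positive spinor
$(\alpha,\beta)$ are
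\begin{equation}\label{e:SW}
D_a(\alpha,\beta)=0,\qquad
iF_a^+=\tfrac r8\big(1-|\alpha|^2+|\beta|^2\big)\,\Omega+r\,\mathfrak q(\alpha,\beta).
\end{equation}
Here $\mathfrak q(\alpha,\beta)$ is pointwise orthogonal to $\Omega$, and its norm is a
universal constant times $|\alpha||\beta|$. Reducible solutions exist exactly when
$$
\Psi=2\pi B^+-\tfrac r8[\Omega]\in H^+
$$
vanishes. We will use three known facts.

\begin{enumerate}[(S1)]
\item \cite[Propositions 2.1 and 2.3]{Ta96} For a compact family of pairs $(\Omega,J)$ there
is a constant $z$, independent of $B$ and $r$, such that every solution satisfies
$$
|\alpha|^2\le1+\frac zr,\qquad |\beta|^2\le\frac zr\Big(\big|1-|\alpha|^2\big|+\frac1r\Big).
$$
\item \cite[Theorem 1.3]{Ta96} Suppose that $(\Omega_i,J_i)\to(\Omega,J)$ smoothly, that
$r_i\to\infty$, and that \eqref{e:SW} has a solution for each $(\Omega_i,J_i,r_i)$, with $B$
fixed. Then $B$ is the class of a $J$-holomorphic cycle.
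\item \cite{LL01b, BK22} Suppose that the Dirac operator has positive index. Let $Q$ be a
compact box of dimension $b_2^+(Y)$ that smoothly parametrizes triples $(\Omega,J,r)$. If the
section $\Psi$ of the bundle $H^+\to Q$ has no zero on $\partial Q$ and has degree $\pm1$
there, then \eqref{e:SW} has a solution over some point of $\partial Q$.
\end{enumerate}

\begin{remark}
Taubes states (S1) and (S2) for a single pair. His estimates are uniform over compact
families, and this is the form used in \cite{Kr97, Sm22}. Statement (S3) is the family wall
crossing formula, evaluated on a point of the Picard torus. One can also see it directly.
Fix the harmonic part of the connection and regard the coordinates of $Q$ as extra unknowns.
If there were no solution over $\partial Q$, finite dimensional approximation \cite{BF04}
would give an $S^1$-map
$(\R^{k}\oplus\C^{l+\mathrm{ind}})^+\to(\R^{k}\oplus\C^{l})^+$ of degree $\pm1$ on the fixed
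spheres. Such a map exists only if $\mathrm{ind}\le0$.
\end{remark}

\begin{lem}\label{l:apriori}
For a compact family of pairs $(\Omega,J)$ there is a constant $C_1$, independent of $B$ and
$r$, with the following property. If \eqref{e:SW} has a solution, then
$$
|B^+|\le C_1\big(1+|B\cdot[\Omega]|\big).
$$
If it has a solution with $r=1$, then $|B^+|\le C_1$.
\end{lem}

\begin{proof}
Pairing with self-dual harmonic forms bounds $|B^+|$ by a constant times
$\|F_a^+\|_{L^1}$. For $r=1$ this norm is bounded by (S1). In general, the wedge product of
\eqref{e:SW} with $\Omega$ gives
$$
\int_Y r\big(1-|\alpha|^2+|\beta|^2\big)\,\Omega\wedge\Omega=16\pi\,B\cdot[\Omega].
$$
Since $r(1-|\alpha|^2)\ge-z$, it follows that $\int r\,|1-|\alpha|^2|$ is at most a constant
times $1+|B\cdot[\Omega]|$. By (S1) the same is true of $\int r^2|\beta|^2$, and hence of
$\int r|\beta|^2$ and $\int r|\alpha||\beta|$. This bounds every term of $F_a^+$.
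\end{proof}

\subsection{Curves in the sum}

We return to the family of Section~\ref{s:twist} and take $B=A^\sharp$.

\begin{prop}\label{p:sum}
There is a constant $C_0$, depending only on the deformation with tori, with the following
property. If $A^2>C_0$ and $A$ satisfies (a), (c) and (d), then for every $\tau_1\in(0,h_0]$
there are $s$ and $t$ such that $A^\sharp$ is the class of a $J_{s,t,\tau_1}$-holomorphic
cycle.
\end{prop}

\begin{proof}
Consider the box
$$
Q=[-S,S]^d\times[0,3]\times[1,r_1]
$$
with coordinates $(s,u,r)$, where $S$ and then $r_1$ will be taken large. It has dimension
$b_2^+(Y)$ by Lemma~\ref{l:bplus}. Choose a smooth function $t(u)\in[t_0,t_1]$ that equals
$t_0$ on $[0,1]$ and $t_1$ on $[2,3]$. Choose also a smooth function
$\tau(u,r)\in[\tau_1,h_0]$, independent of $r$ for $r\ge2$, such that
$$
\tau=h_0\ \mbox{ if $u\in\{0,3\}$ or $r=1$},\qquad
\tau=\tau_1\ \mbox{ if $u\in[1,2]$ and $r\ge2$}.
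$$
Over $(s,u,r)$ we use the parameter $r$ and the pair with indices $(s,t(u),\tau(u,r))$.
Write $\Omega$ for the class of its symplectic form. If $d=0$, everything said below about
$s$ is vacuous.

\smallskip\noindent
\emph{Step 1: solutions over $\partial Q$ can only lie on the face $r=r_1$.}
Write $s=s'+\gamma$ with $s'\in[0,1]^d$ and $\gamma\in\Z^d$. By Lemma~\ref{l:periodic}, a
solution at $s$ gives a solution at $s'$ for the class $B_\gamma=A^\sharp-\rho_A(\gamma)$.
By \eqref{e:sharp},
$$
B_\gamma^2=A^2,\qquad B_\gamma\cdot\Omega=A\cdot[\w_t].
$$
Let $C_1$ be the constant of Lemma~\ref{l:apriori} for the compact family $s'\in[0,1]^d$,
$t\in[0,1]$, $\tau=h_0$. It depends neither on $A$ nor on $\tau_1$. On the faces $u=0$ and
$u=3$ we have $A\cdot[\w_t]=-1$. A solution over these faces, or over the face $r=1$, would
therefore give $A^2\le|B_\gamma^+|^2\le4C_1^2$. We exclude this by taking $C_0\ge4C_1^2$.

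Next apply the lemma to the larger compact family with $\tau\in[\tau_1,h_0]$. It bounds
$|B_\gamma^+|$ independently of $r$ and $\gamma$. Since $B_\gamma^2$ is fixed, $|B_\gamma|$
is bounded, and hence so is $\gamma$. So for $S$ large, independently of $r_1$, there is no
solution with $s\in\partial[-S,S]^d$.

\smallskip\noindent
\emph{Step 2: a trivialization of $H^+$.}
A nonzero class $\rho\in R$ has square zero, so $|\rho^+|^2=\frac12|\rho|^2>0$. Hence the map
$H^+\to R^*$ given by the intersection form is onto. Its kernel $H^+\cap R^\perp$ is a plane
containing $\Omega$. Let $e$ be a continuous unit vector in this plane orthogonal to $\Omega$.
Pairing with $R$, $e$ and $\Omega$ trivializes $H^+$. In this trivialization the components of
$\Psi/2\pi$ are
$$
\Psi_1=\big(\rho\mapsto (A^\sharp)^+\cdot\rho\big)\in R^*,\qquad
\Psi_2=A^\sharp\cdot e,\qquad
\Psi_3=A\cdot[\w_t]-\frac{r}{16\pi}[\w_t]^2 .
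$$
We enlarge $C_0$ so that $C_0[\w_t]^2>\max\{1,([\w_t]^2)^2\}$ for all $t$.

\smallskip\noindent
\emph{Step 3: the degree of $\Psi$ on $\partial Q$ is $\pm1$.}
We examine the three components in turn.

By Lemma~\ref{l:periodic}, the norm of $A^\sharp+\rho_A(s)$ in the metric at $s$ is bounded
by a constant $C_2$ independent of $s$. By the same lemma, the norms that these metrics induce
on $R$ are uniformly equivalent. Thus
$$
\Psi_1(\rho_A(s))\le C_2|\rho_A(s)|-\tfrac12|\rho_A(s)|^2<0
\qquad\mbox{for } s\in\partial[-S,S]^d,
$$
once $S$ is large.

The intersection form on $R^\perp/R$ has exactly two positive directions. So the ordered
bases of positive planes in $R^\perp/R$ form two connected components, and two bases
$(v_1,v_2)$ and $(v_1',v_2')$ lie in the same component exactly when
$\det(v_i\cdot v_j')>0$. This determinant is never zero. The bases $(\Omega,e)$ all lie in
one component, since $Q$ is connected. On the faces $u=0$ and $u=3$ we have
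$\Omega\cdot A^\sharp=-1$, so $(\Omega,A^\sharp)$ is a basis of a positive plane. Its
determinant against $(\Omega,e)$ is $\Omega^2\,\Psi_2$. The determinant of a basis
$(\Omega,A^\sharp)$ from the face $u=0$ against one from the face $u=3$ is
$$
\big([\w_{t_0}]\cdot[\w_{t_1}]\big)A^2-1,
$$
which is negative by (d). Hence $\Psi_2$ has one constant sign on the face $u=0$ and the
opposite sign on the face $u=3$.

For $r_1$ large we have $\Psi_3<0$ on the face $r=r_1$. Consider a point of the face $r=1$
where $\Psi_1$ and $\Psi_2$ vanish. There $(A^\sharp)^+$ is a multiple of $\Omega$, so
$(A\cdot[\w_t])^2\ge A^2[\w_t]^2>\max\{1,([\w_t]^2)^2\}$. Since $A\cdot[\w_t]\ge-1$, this
forces $A\cdot[\w_t]>[\w_t]^2$, and so $\Psi_3>0$.

It follows that we can deform $\Psi_3$ linearly to $2-r$ without creating zeros of $\Psi$ on
$\partial Q$. After that we can deform $\Psi_2$ linearly to $\pm(u-\frac32)$, and $\Psi_1$
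linearly to $-s$, where $R^*$ is identified with $\R^d$ by the transpose of $\rho_A$. The
resulting map has degree $\pm1$.

\smallskip\noindent
\emph{Step 4: the limit $r_1\to\infty$.}
By Lemma~\ref{l:index}, (S3) and Step 1, for every large $r_1$ there is a solution over a
point $(s,u,r_1)$, with $(s,u)$ in a fixed compact set. By (S2), $A^\sharp$ is the class of a
$J_{s,t(u),\tau(u,2)}$-holomorphic cycle for some $(s,u)$. The area $A\cdot[\w_{t(u)}]$ of
this cycle cannot be $-1$. So $u\in(1,2)$ and $\tau(u,2)=\tau_1$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:curves}}

It remains to close up the necks.

\begin{proof}[Proof of Theorem~\ref{t:curves}]
Apply Proposition~\ref{p:sum} to a sequence $\tau_i\to0$. We get cycles $Z_i$ in the class
$A^\sharp$, and we may assume that their parameters $t^{(i)}$ converge to some $t$. The
restriction of $Z_i$ to $Y_{\tau_i}\subset X$ is $J_{t^{(i)}}$-holomorphic, and its area is
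at most $A\cdot[\w_{t^{(i)}}]$. By the Federer--Fleming compactness theorem, a subsequence
converges on $X\setminus\bT$ to a closed integral current. This current is positive of type
$(1,1)$ for $J_t$, and its area is at most $A\cdot[\w_t]$. Such a current is a locally finite
sum of $J_t$-holomorphic curves \cite{RT09}. Since $J_t$ is integrable near $\bT$ and the
area is finite, Bishop's theorem \cite{Bis64} extends it across $\bT$. We obtain a
$J_t$-holomorphic cycle $\sum_l m_lC_l$ in $X$. Its class $A'$ satisfies
$$
A'\cdot[\w_t]\le A\cdot[\w_t].
$$

A class in $I^\perp$ is represented by a closed form $\eta$ that vanishes on $U$, and
$\int_{Z_i}\eta=A^\sharp\cdot[\eta^\sharp]=A\cdot[\eta]$. So $A'=A+\iota$ with $\iota\in I$
and $\iota\cdot[\w_t]\le0$. By (a) and Definition~\ref{d:tori}, the restrictions of $A$ and
$[\w_t]$ to $I$ are positive multiples of each other, so $A\cdot\iota\le0$. Moreover $I$ is
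isotropic, it is orthogonal to $K$ by the adjunction formula, and it is spanned by tori.
Therefore
\begin{equation}\label{e:compare}
(A')^2\le A^2,\qquad K\cdot A'=K\cdot A,\qquad \|A'\|=\|A\| .
\end{equation}

We claim that every component $C=C_l$ satisfies
\begin{equation}\label{e:component}
\|C\|\le2\,(A'+K)\cdot C .
\end{equation}
If $C$ is an exceptional sphere, then $\|C\|=0$, while $K\cdot C=-1$ and
$A'\cdot C=A\cdot C\ge1$ by (b). Suppose that it is not, and let $g$ be its geometric genus.
The adjunction formula gives
$$
C^2+K\cdot C=2g-2+2\delta,
$$
where the integer $\delta\ge0$ vanishes exactly when $C$ is embedded. With \eqref{e:generic}
this gives $C^2\ge g-1+2\delta$, and hence $C^2\ge0$. An embedded symplectic sphere of
nonnegative square would force $b_2^+(X)=1$ \cite{Mc90}, so $g+\delta\ge1$. Therefore
$$
\|C\|\le\max\{0,4g-4\}\le2\,(C^2+K\cdot C).
$$
Positivity of intersections gives $C^2\le m_lC^2\le A'\cdot C$, which proves
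\eqref{e:component}.

Summing with the multiplicities $m_l$ gives $\|A'\|\le2\,((A')^2+K\cdot A')$. Now
\eqref{e:norm} follows from \eqref{e:compare}.
\end{proof}

\section{Symplectic tori in products of surfaces}\label{s:examples}

In this section $\Sigma$ is a closed oriented surface of genus $g=51$, with an area form
$\sigma$ of total area $1$. We give $M=\Sigma\times\Sigma$ the symplectic form
$\kappa=p_1^*\sigma-p_2^*\sigma$ and the orientation that it defines. The diagonal $L$ is
Lagrangian, and we orient it by $p_1$. Put $x_1=[p_1^*\sigma]$ and $x_2=-[p_2^*\sigma]$. Then
$x_1^2=x_2^2=0$ and
\begin{equation}\label{e:products}
x_1\cdot x_2=1,\quad x_1\cdot L=1,\quad x_2\cdot L=-1,\quad L^2=100,\quad K_M=100(x_1+x_2).
\end{equation}

\subsection{A family of Lagrangian tori}

We need tori that span a large isotropic subspace in a whole tower of covers, and that
nevertheless meet $L$ only once in total.

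Write $\Sigma$ as the double of a sphere with $g+1$ holes. Let $\alpha_0,\dots,\alpha_g$ be
the oriented boundary circles. The only relation among their classes is $\sum\alpha_i=0$.
Since $g$ is odd, there is a homomorphism $\chi:H_1(\Sigma;\Z)\to\Z$ with
$\chi(\alpha_i)=(-1)^i$.

For each $i$ there is a subsurface $S_i\subset\Sigma\setminus\alpha_i$, of genus $g-1$ and
with one boundary circle, on which $\chi$ vanishes. To see this, take a symplectic basis of
$H_1(\Sigma;\Z)$ whose first pair begins with $\alpha_i$. Add multiples of $\alpha_i$ to the
vectors of the other $g-1$ pairs to put them in $\ker\chi$, and correct the partner of
$\alpha_i$ to restore a symplectic basis. This basis is realized by a geometric symplectic
basis containing the curve $\alpha_i$, and its last $g-1$ pairs fill the required subsurface.
Let $\mathcal B_i$ consist of these $2g-2$ curves in $S_i$ and one parallel copy of
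$\alpha_i$. Let $\beta_*$ be a simple closed curve meeting $\alpha_0$ transversely in one
point.

Let $\cT$ be the finite family of tori
$$
\alpha_i\times\beta\quad(0\le i\le g,\ \beta\in\mathcal B_i),\qquad
T_*=\alpha_0\times\beta_* ,
$$
where each torus uses its own parallel copy of $\alpha_i$, very close to $\alpha_i$, as its
first factor. These tori are pairwise disjoint, their classes are primitive, and they are
Lagrangian for every product form. Only $T_*$ meets $L$, and it does so transversely in one
point. We orient it so that $L\cdot T_*=1$.

Let $\Sigma_n\to\Sigma$ be the cyclic cover defined by $\chi$ modulo $n$. It has genus
$g_n=n(g-1)+1$. Put $M_n=\Sigma\times\Sigma_n$, an $n$-fold cover of $M$ with
$b_2^+(M_n)=2gg_n+1$. We use the same letters for forms and classes on $M$ and for their
pullbacks. Pulling back multiplies intersection numbers by $n$.

\begin{lem}\label{l:span}
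The components of the preimages in $M_n$ of the tori in $\cT$ have primitive classes, and
these classes span a subspace of dimension $b_2^+(M_n)-1$.
\end{lem}

\begin{proof}
Each component is a product of two nonseparating simple closed curves, so its class is
primitive. All the classes lie in $V\otimes H_1(\Sigma_n)$, where $V$ is the span of the
$\alpha_i$. This space has dimension $2gg_n$. Let $\xi$ be a linear functional on it that
vanishes on all the components. We must show that $\xi=0$.

The preimage $\alpha_i'\subset\Sigma_n$ of $\alpha_i$ is connected, and the preimage of $S_i$
consists of $n$ copies of $S_i$. So the lifts of the curves in $\mathcal B_i$ span a space of
dimension $2n(g-1)+1=2g_n-1$, which must be the orthogonal complement of $\alpha_i'$. Hence
$\xi(\alpha_i\otimes v)=k_i\,(\alpha_i'\cdot v)$ for some constants $k_i$. The relation
$\sum\alpha_i=0$ gives $\sum k_i\alpha_i'=0$. Pushing this forward to $\Sigma$ shows that all
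the $k_i$ are equal. Finally, a component of the preimage of $\beta_*$ has nonzero
intersection number with $\alpha_0'$, so $k_0=0$.
\end{proof}

\subsection{Inflating along the diagonal}

The next form is a variant of the magnetic forms that McDuff used in \cite{Mc91}.

\begin{lem}\label{l:thom}
There is a closed form $\nu_0$ in the class $L$ such that $\kappa+s\nu_0$ is symplectic for
all $s$, the restriction of $\nu_0$ to $T_*$ is nonnegative, and $\nu_0$ vanishes near the
other tori of $\cT$.
\end{lem}

\begin{proof}
Choose a Weinstein neighborhood of $L$ that meets $T_*$ in a cotangent fiber and misses the
other tori. Give $L$ a hyperbolic metric. Its unit cotangent bundle has a coframe
$(\lambda,\lambda',\vartheta)$ with $d\lambda=\vartheta\wedge\lambda'$ and
$d\vartheta=\pm\lambda\wedge\lambda'$. Away from $L$ we have $\kappa=\pm d(r\lambda)$, where
$r$ is the fiberwise norm. Put $\nu_0=d(f(r)\vartheta)$, where $f$ is constant near $0$, has
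small support, and $|f|$ is nonincreasing. This extends smoothly over $L$, and for the right
value of $f(0)$ it is a Thom form. We have
$$
\kappa\wedge\nu_0=0,\qquad \nu_0\wedge\nu_0=2ff'\,dr\wedge\vartheta\wedge d\vartheta .
$$
The second form does not change sign and its integral is $L^2>0$, so it is nonnegative. Hence
$(\kappa+s\nu_0)^2\ge\kappa^2$. The restriction $f'\,dr\wedge\vartheta$ of $\nu_0$ to $T_*$
does not change sign either, and its integral is $1$.
\end{proof}

Fix a torus $T_\circ=\alpha_0\times\beta$ in $\cT$ with $\beta\subset S_0$. Its preimage in
$M_n$ consists of $n$ copies of it. Since its class is primitive, there is an integral class
that is $\pm1$ on $T_\circ$, positive on $T_*$, and nonzero on every torus of $\cT$. Orient
the tori so that all these values are positive. Represent the class by a closed form $\nu_1$
that restricts to a positive area form on each torus. Put
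$$
\nu=\nu_0+\eps\nu_1,\qquad \ell=[\nu],
$$
where $1/\eps$ is a large integer. Then $\nu$ is an area form on every $T\in\cT$, and
$\ell\cdot T$ is a positive integer multiple of $\ell\cdot T_\circ=\eps$.

The \emph{reference path} on $M$ consists of the two straight segments
\begin{equation}\label{e:path}
\tfrac12p_1^*\sigma-p_2^*\sigma+s_0\nu\ \longrightarrow\ \kappa+s_0\nu\ \longrightarrow\
\delta\kappa+\nu ,
\end{equation}
parametrized smoothly. Here we first choose a small rational number $\delta>0$, and then
choose $\eps$ and $s_0>0$ sufficiently small. By Lemma~\ref{l:thom} and compactness,
$\kappa+s\nu$ is then symplectic for $0\le s\le1/\delta$. So all forms on the path are
symplectic, and the tori of $\cT$ are symplectic for all of them. Define the rational classes
$$
a=\ell+\delta(x_1+x_2),\qquad \theta=\ell+\tfrac1{10}(x_1+x_2).
$$
Thus $a$ is the class at the end of the path.

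\begin{lem}\label{l:numbers}
For small enough $\delta$, $\eps$ and $s_0$, the following hold on $M$.
\begin{enumerate}[(1)]
\item $99<a^2<101$, \ $0<\theta^2<101$, \ and \
$(a\cdot\theta)^2<(1-10^{-4})\,a^2\,\theta^2$.
\item $x_1\cdot\theta>1$, \ $K_M\cdot\theta>0$, \ and \
$K_M\cdot\theta+3\sum_{T\in\cT}\theta\cdot T<24$.
\item Every class $x$ on the reference path satisfies $x\cdot a<0$ or
$x\cdot\theta>\frac1{20}$. The initial class satisfies $x\cdot\theta<0$.
\end{enumerate}
\end{lem}

\noindent
This is a computation with \eqref{e:products}, given in Appendix~\ref{a:numbers}. We now fix
$\delta$, $\eps$ and $s_0$. None of these choices depends on $n$.

\subsection{The manifolds $X_n$}

By Lemma~\ref{l:span} we can choose linearly independent components $T_0,\dots,T_p$ of the
preimage of $\cT$ in $M_n$, with $p=b_2^+(M_n)-2$ and with $T_0$ a copy of $T_\circ$. Since
$x_1$ and $x_2$ vanish on the tori, every class on the reference path restricts to their span
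as a positive multiple of $\ell$, and so does $\theta$. Also
\begin{equation}\label{e:areas}
\ell\cdot T_j=\mu_j\,\ell\cdot T_0\ \mbox{ with } \mu_j\in\Z_{>0},\qquad
\sum_{j=0}^p\theta\cdot T_j\le n\sum_{T\in\cT}\theta\cdot T .
\end{equation}

Let $X_n$ be the result of knot surgery \cite{FS98} on $M_n$ along each of $T_0,\dots,T_p$,
using the trefoil. Thus a small neighborhood $S^1_x\times S^1_y\times D$ of each torus is
replaced by $S^1_x\times P$. Here $P\to S^1_y$ is the fibered trefoil exterior, and the
boundary of its fiber $F$ is glued to $\partial D$. A homology equivalence
$P\to S^1_y\times D$ that is the identity near the boundary defines a degree one map
$X_n\to M_n$. This map induces an isomorphism on integral homology, which we use as an
identification.

A path of symplectic forms on $M_n$ for which the $T_j$ are symplectic gives a path on $X_n$.
Indeed, put the forms in the normal form \eqref{e:normal}, and replace the area form of $D$
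by a monodromy invariant area form on $F$ with the same area and the same germ at the
boundary. The cohomology classes are unchanged, because a compactly supported class of degree
two in $S^1\times P$ is determined by its integral over $F$. In this way we regard the
reference path as a path on $X_n$. We let $\w_n$ be its final form, so that $[\w_n]=a$. The
canonical class is
\begin{equation}\label{e:canonical}
K_{X_n}=K_M+2(T_0+\dots+T_p).
\end{equation}

Since $M_n$ is aspherical, $X_n$ has no nonzero spherical class in $H_2$, and in particular it
is minimal. It has $K_{X_n}^2>0$ and $b_2^+>1$, so its Kodaira dimension is $2$. Part (1) of
Theorem~\ref{t:packing} follows from Lemma~\ref{l:numbers}(1), if $N$ is any positive integer
for which $Na$ is integral on $M$.

The purpose of the surgery is the next lemma. Let $\tX=X_n\#k\overline{\CP}^2$, with
exceptional classes $E_1,\dots,E_k$ and canonical class $K=K_{X_n}+\sum E_i$. Every spherical
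class of $\tX$ lies in the span of the $E_i$. Hence the $E_i$ are the only exceptional
classes.

\begin{lem}\label{l:persist}
Let $\w_u$, $u\in[0,1]$, be a smooth path of symplectic forms on $\tX$ in the deformation
class of a blow-up of $\w_n$. Then there is a smooth function $u:[0,1]\to[0,1]$, with
$u(0)=0$ and $u(1)=1$, and there are smooth families of pairwise disjoint embedded
$\w_{u(t)}$-symplectic tori in the classes $T_0,\dots,T_p$.
\end{lem}

\begin{proof}
Choose a generic path $J_u$ of compatible almost complex structures. Then \eqref{e:generic}
holds for all irreducible $J_u$-holomorphic curves. In particular a holomorphic sphere has
square at least $-1$ and has $K\cdot C<0$, so its class is one of the $E_i$.

We first show that the space of pairs $(u,C)$, with $C$ an embedded $J_u$-holomorphic torus
in the class $T_j$, is compact. Since $T_j$ is not in the span of the $E_i$, a Gromov limit
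of such tori gives a decomposition
$$
T_j=m\,C'+\sum_i m_iE_i,\qquad m\ge1,\quad m_i\ge0,
$$
where $C'$ has geometric genus one. We have $K\cdot T_j=0$, $K\cdot C'\le0$ and
$K\cdot E_i=-1$, so all the $m_i$ vanish. Since $T_j$ is primitive, $m=1$. By the adjunction
formula $C'$ is embedded, and compactness follows. The same argument applies to any path of
forms. So the number of these tori modulo $2$, for a generic $J$, depends only on the
deformation class.

Next we show that this number is odd. Label the spin$^c$ structures by the classes $B$ that
twist the canonical one. The manifold $M_n$ is a minimal K\"ahler surface of general type, so
its Seiberg--Witten invariant is $\pm1$ for $B=0$ and $B=K_M$, and zero otherwise
\cite{Wi94}. Knot surgery multiplies the invariant by the Alexander polynomial \cite{FS98}.
For arbitrary homologically essential tori this formula follows from \cite{Ta01} and
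\cite{MT96}. Thus
$$
\sum_B\SW_{X_n}(B)\,q^B\equiv(1+q^{K_M})\prod_{j=0}^p\big(1+q^{T_j}+q^{2T_j}\big)\pmod 2 .
$$
The classes $K_M,T_0,\dots,T_p$ are linearly independent, so $\SW_{X_n}(T_j)$ is odd. By the
blow-up formula, so is $\SW_{\tX}(T_j)$.

By Taubes \cite{Ta00} this invariant is, up to sign, a weighted count of holomorphic cycles
in the class $T_j$. We compute the count with a convenient form. Since $T_j$ is primitive and
the tori are independent, $M_n$ has a closed integral $2$-form $\nu'$ that is an area form on
each of $T_0,\dots,T_p$ and gives $T_j$ area $1$. For a large integer $N'$, the form
$N'\kappa+\nu'$ is symplectic, and it is joined to the reference path through forms for which
the tori are symplectic. It also admits $k$ disjoint balls $B(1)$ away from the tori. Surgery
and blow-up now give an integral form on $\tX$, in our deformation class, for which $T_j$ has
area $1$. For this form Taubes' count involves only connected embedded tori of multiplicity
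one, each with weight $\pm1$. So their number is odd.

Finally, for the generic path $J_u$ the space of tuples $(u,C_0,\dots,C_p)$, with $C_j$ a
$J_u$-holomorphic torus in the class $T_j$, is a compact $1$-manifold. Its boundary lies over
$u=0$ and $u=1$, with an odd number of points over each. So one of its arcs joins $u=0$ to
$u=1$, and we parametrize this arc by $t$. The tori in a tuple are disjoint by positivity of
intersections.
\end{proof}

\section{Obstructions to ball packings}\label{s:packings}

\subsection{Proof of Theorem~\ref{t:packing}}

\begin{proof}[Proof of Theorem~\ref{t:packing}]
It remains to prove part (2). In this proof, products of $a$, $\theta$, $x$, $x_1$ and $K_M$
with one another are computed on $M$, so that the factor $n$ is always displayed. Suppose
that $1\le k\le n$ and that there is an iterated blow-up with
$\sum c_i^2\ge(1-10^{-4})\,n\,a^2$. Define $b>0$ by
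$$
b^2\sum c_i^2=n\,\theta^2 .
$$
Lemma~\ref{l:numbers}(1) and the Cauchy--Schwarz inequality give
\begin{equation}\label{e:b}
b\sum c_i^2>n\,a\cdot\theta,\qquad b\sum c_i\le\sqrt{kn\,\theta^2}<11\,n .
\end{equation}

\smallskip\noindent
\emph{The deformation.}
There is a smooth path of symplectic forms on $\tX$ that ends at the given iterated blow-up
and consists of two parts.
\begin{enumerate}[(i)]
\item On the first part the classes are $x-\sum\eps_iE_i$. Here $x$ runs through the
reference path, and the constants $\eps_i>0$ are so small that $b\sum\eps_ic_i<n/20$.
\item On the second part the classes are $a-\sum c_i'E_i$, with varying $c_i'>0$.
\end{enumerate}
This follows by induction on $k$, using the blow-up construction with parameters
\cite{MP94}. Given the path for the first $k-1$ blow-ups, choose along it a smooth family of
Darboux balls of tiny capacity $\eps_k$ that ends with the restriction of the given embedding
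of $B(c_k)$. Blow up this family, and then let the capacity grow from $\eps_k$ to $c_k$.

Apply Lemma~\ref{l:persist} to this path, and write $\w_t$ for $\w_{u(t)}$. By
\eqref{e:areas} we obtain a deformation with tori. Let $C_0$ be its constant from
Theorem~\ref{t:curves}.

\smallskip\noindent
\emph{The class.}
Let $\lambda\to\infty$ through integers for which $\lambda\theta$ is integral. All the other
data are now fixed, and $O(\cdot)$ refers to this limit. Put
$$
A=\lambda\theta-\sum_{i=1}^k m_iE_i,\qquad
\Delta=A^2-K\cdot A-2\sum_{j=1}^pA\cdot T_j ,
$$
where $m_i=\lfloor\lambda bc_i\rfloor$ for $i\ge2$. By the definition of $b$,
$$
\Delta=(\lambda bc_1)^2-m_1^2-m_1+O(\lambda),
$$
with an error term independent of $m_1$. Let $m_1$ be the largest integer for which
$\Delta\ge b_1(\tX)$. Then
\begin{equation}\label{e:Delta}
m_1=\lambda bc_1+O(1),\qquad b_1(\tX)\le\Delta\le2m_1+O(1).
\end{equation}
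By \eqref{e:canonical},
\begin{equation}\label{e:KA}
K\cdot A=\lambda\Big(n\,K_M\cdot\theta+2\sum_{j=0}^p\theta\cdot T_j\Big)+\sum m_i .
\end{equation}
In particular $A^2\ge\sum m_i>C_0$ for large $\lambda$. Conditions (a), (b) and (c) of
Theorem~\ref{t:curves} hold by \eqref{e:areas}, by the positivity of the $m_i$, and by
\eqref{e:Delta}.

\smallskip\noindent
\emph{Condition (d).}
On the first part of the path we have, uniformly,
$$
[\w_t]\cdot A=\lambda\Big(n\,x\cdot\theta-b\sum\eps_ic_i\Big)+O(1).
$$
By Lemma~\ref{l:numbers}(3) this tends to $-\infty$ at $t=0$. By the same lemma, for large
$\lambda$ it is positive whenever $x\cdot a\ge0$. In particular it is positive where the two
parts meet. At $t=1$,
$$
[\w_1]\cdot A=\lambda\Big(n\,a\cdot\theta-b\sum c_i^2\Big)+O(1),
$$
which tends to $-\infty$ by \eqref{e:b}.

So the set of $t$ with $[\w_t]\cdot A\le-1$ is the disjoint union of two closed sets
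$F_0\ni0$ and $F_1\ni1$, according to the part of the path in which $u(t)$ lies. Put
$t_1=\min F_1$ and $t_0=\max(F_0\cap[0,t_1])$. Then $[\w_t]\cdot A\ge-1$ on $[t_0,t_1]$, with
equality at both ends. At $t_0$ we must have $x\cdot a<0$, and therefore
$$
[\w_{t_0}]\cdot[\w_{t_1}]=n\,x\cdot a-\sum\eps_ic_i'<0 .
$$

\smallskip\noindent
\emph{The contradiction.}
Theorem~\ref{t:curves} applies. Using \eqref{e:Delta}, \eqref{e:KA} and \eqref{e:areas}, and
then \eqref{e:b} and Lemma~\ref{l:numbers}(2), we get
\begin{align*}
\|A\|&\le2\Delta+4K\cdot A+4\sum_{j=1}^pA\cdot T_j\\
&\le8\sum m_i+4\lambda n\Big(K_M\cdot\theta+3\sum_{T\in\cT}\theta\cdot T\Big)+O(1)\\
&\le(88+96)\,\lambda n+O(1).
\end{align*}
On the other hand, the map $\tX\to X_n\to M_n\to\Sigma$ to the first factor sends $A$ to
$\lambda n\,(x_1\cdot\theta)[\Sigma]$. Since $\|[\Sigma]\|=200$ and $x_1\cdot\theta>1$, this
gives
$$
\|A\|\ge200\,\lambda n .
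$$
The two inequalities are incompatible for large $\lambda$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:width} and further questions}

\begin{proof}[Proof of Theorem~\ref{t:width}]
Start with $(X_n,\w_n)$. As long as the current manifold contains a symplectically embedded
copy of $B(11)$, choose one and blow it up. Each step lowers the square of the symplectic
class by $121$, and $[\w_n]^2<101n$. So the process stops after $k<n$ steps, at a manifold
$(Z_n,\w_n')$ with $c_G(Z_n,\w_n')\le11$. By Theorem~\ref{t:packing},
$$
[\w_n']^2=[\w_n]^2-121k>10^{-4}\cdot99\,n .
$$
The form $N\w_n'$ is integral, its Gromov width is at most $C=11N$, and its volume tends to
infinity with $n$. Blowing up changes neither $b_2^+$ nor the Kodaira dimension.
\end{proof}

\begin{remark}
The proof does not say how many balls are blown up, or which ones, and it does not produce
minimal manifolds. We do not know whether the ratio $c_G^2/\vol$ can tend to zero among
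minimal manifolds with $b_2^+>1$. The constant $C$ is larger than $1$, so Biran's conjecture
is not decided here. Neither is the connectedness of the space of ball packings, which is the
subject of \cite{Mc98, BLW14} and remains open when $b_2^+>1$.
\end{remark}

\appendix

\section{The numerical constants}\label{a:numbers}

\begin{proof}[Proof of Lemma~\ref{l:numbers}]
The form $\nu_1$ is fixed. So as $\delta$, $\eps$ and $s_0$ tend to zero, the classes $\ell$
and $a$ tend to $L$, and $\theta$ tends to $L+\frac1{10}(x_1+x_2)$. By \eqref{e:products},
and since $T_*$ is the only torus of $\cT$ that meets $L$, we have the following limits.
\begin{center}
\begin{tabular}{c|c|c|c|c|c}
$a^2$ & $a\cdot\theta$ & $\theta^2$ & $x_1\cdot\theta$ & $K_M\cdot\theta$ &
$\sum_{T\in\cT}\theta\cdot T$\\ \hline
$100$ & $100$ & $100.02$ & $1.1$ & $20$ & $1$
\end{tabular}
\end{center}
The ratio $(a\cdot\theta)^2/(a^2\theta^2)$ tends to $1-\frac1{5001}<1-10^{-4}$. This gives
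parts (1) and (2).

On the first segment of \eqref{e:path} the classes are $x=vx_1+x_2+s_0\ell$, with
$\frac12\le v\le1$. Uniformly in $v$,
$$
x\cdot a\to v-1,\qquad x\cdot\theta\to1.1\,v-0.9 .
$$
The first limit is at most $-0.1$ for $v\le0.9$. The second is at least $0.09$ for $v\ge0.9$,
and it is $-0.35$ at $v=\frac12$. On the second segment, $x\cdot\theta$ lies between its
values at the two ends, which tend to $0.2$ and $100$. This gives part (3).
\end{proof}

\end{document}
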